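# The singular set of a stationary integral varifold has codimension at least one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular set of a stationary integral $m$-varifold in a smooth Riemannian manifold has Hausdorff dimension at most $m-1$. The singular points at which the varifold decays to a plane at a power rate have dimension at most $m-2$. Both bounds are sharp. No assumption is made on codimension, multiplicity, stability or graphicality.

## 1. Introduction

Let $V$ be a stationary integral $m$-varifold in a smooth Riemannian manifold $(M^{m+k},g)$. A point of $\operatorname{spt}V$ is *regular* if near it $V$ is an integer multiple of a smooth embedded minimal submanifold. The other points form the closed set $\operatorname{Sing}V$. Write $\mathbf B_r(p)$ for balls in $M$, and put
$$\mathsf h_\Sigma(p,r)=\sup\{\operatorname{dist}(\xi,\Sigma):\xi\in\operatorname{spt}V\cap\mathbf B_r(p)\}.$$

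**Theorem A.** $\dim_{\mathcal H}\operatorname{Sing}V\le m-1$. In particular, $V$ is regular almost everywhere.

**Theorem B.** Let $\mathcal B$ be the set of $p\in\operatorname{Sing}V$ such that $\mathsf h_\Sigma(p,r)=O(r^{1+\alpha})$ for some $\alpha>0$ and some smooth $m$-submanifold $\Sigma\ni p$. Then $\dim_{\mathcal H}\mathcal B\le m-2$.

**Theorem C.** If $p\in\operatorname{spt}V$ and $\mathsf h_\Sigma(p,r)=O(r^N)$ for all $N$, where $\Sigma\ni p$ is a smooth minimal $m$-submanifold, then $p$ is regular.

Two planes meeting along an $(m-1)$-plane show that Theorem A is sharp. The variety $\{w^2=z^3\}\times\mathbb R^{m-2}$ does the same for Theorem B. Theorem A applies to the Almgren–Pitts min-max varifolds in every dimension and codimension.

**Previous results.** Allard [1] proved in 1972 that the regular set is dense. Whether it has full measure has since been a central question; see [5, 6, 12]. For general $V$, the support is $C^2$-rectifiable (Menne [14]) and $C^\infty$-rectifiable (Brena–De Lellis–Franceschini [6]), and the non-flat strata are rectifiable (Naber–Valtorta [15]). Bounds for the whole singular set have required further hypotheses:

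- area minimization (Almgren [3]), or stability in codimension one with a structural condition (Wickramasekera [18]);
- two-valued Lipschitz graphs, or multiplicity-two hypercurrents (Hirsch–Spolaor [10, 11]; see also [4]);
- an $\varepsilon$-regularity property (Krummel–Minter–Wickramasekera [12]);
- $C^{1,\alpha}$ multivalued graphs (Simon–Wickramasekera [17] for two values, Luchese [13] in general).

The branch-set bounds of [12, 13] reduce to points with power decay, so Theorem B extends them to all stationary integral varifolds. Infinite topology can accumulate at a flat singular point [7], so a graphical description is not available in general.

**Method.** Suppose $V$ is close to a minimal submanifold. Let $\nu$ be its mass excess and $\mathbf t$ its tilt excess, viewed as measures. For graphs of small slope, $2\nu\approx\mathbf t$. In general small necks can destroy this relation. However, the frequency method needs only the inequality $2\nu\le\mathbf t$. Theorem 2.2 proves it with an error smaller than every power of a logarithm. Sections 5–7 deduce the main theorems.

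The frequency function, the Lipschitz approximation and the removal of the average come from Almgren [3]. Approximation by exact minimal surfaces is used in [6], and measure-valued blow-ups in [10]. Lemmas 3.3 and 5.1 adapt arguments of Gehring and of Weiss.

I recall the term "signed excess", and the plan of combining a one-sided bound for it with a frequency function over fitted minimal graphs, from an announcement attributed to OpenAI concerning the Euclidean case of Theorem A. I cannot confirm this recollection or give a reference, and I use no statement from it. If it is accurate, priority for that case belongs there.

**Conventions.** We use the standard theory of varifolds and Hausdorff measures [1, 16], the extension theorem and Poincaré inequality for $Q$-valued maps [8], and elliptic estimates.

Replacing $V$ by $V\times\mathbb R^2$, we assume $m\ge3$. The theorems are local. We therefore embed a compact piece of $M$ isometrically in Euclidean space and always work in a large dilation of it. Monotonicity gives $\|V\|(\mathbf B_r)\le\Theta_0r^m$ for all balls considered. Constants $c,C$ may depend on $m,k,\Theta_0$. We write $\langle u\rangle_B$ for the mean of $u$ on $B$.

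## 2. A varifold near a minimal submanifold

### 2.1 First variation

Let $\Sigma$ be an embedded minimal $m$-disc. Assume that its second fundamental form $\mathrm{II}$, with eight derivatives, and the geometry of $M$ are bounded by a small constant $\kappa$. Identify a tubular neighbourhood with a disc bundle in $N\Sigma$, with points $(x,y)$ and projection $\mathsf p(x,y)=x$. Write $B_r(x)$ for balls in $\Sigma$ and $C_r(x)=\mathsf p^{-1}B_r(x)$.

The normal connection splits each tangent space as $T_x\Sigma\oplus N_x\Sigma$. If $g_0$ is the resulting product metric, then $g=g_0-2\langle\mathrm{II},y\rangle+O(\kappa|y|^2)$. Write the $g_0$-orthogonal projection onto an $m$-plane $S$ as
$$\begin{pmatrix}I-\mathsf a&\mathsf b^T\\ \mathsf b&\mathsf c\end{pmatrix}.$$
Then $\tau^2:=\operatorname{tr}\mathsf a=\operatorname{tr}\mathsf c$ and $\mathsf b^T\mathsf b\le\mathsf a$. For a horizontal field $X(x,y)$ and a vertical field $Y(x,y)$,
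$$\operatorname{div}_S(X+Y)=(I-\mathsf a):\nabla_xX+\mathsf b^T:D_yX+\mathsf b:\nabla_xY+\mathsf c:D_yY-\mathcal Ry\cdot Y+\mathrm{Err}.\tag{2.1}$$
Here $\mathcal J=\Delta^\perp+\mathcal R$ is the Jacobi operator, and
$$\begin{aligned}|\mathrm{Err}|\le C\kappa\big[&(|X|+|Y|)(\tau^2+|y|^2)+(|\nabla_xX|+|D_yY|)(|y|\tau^2+|y|^2)\\&+(|D_yX|+|\nabla_xY|)(|y|\tau+|y|^2)\big].\end{aligned}$$

To verify this, use linearity in the first jet of the field. If the field vanishes at the point, its divergence is the trace of its derivative composed with the $g$-projection onto $S$. For a block diagonal metric, the diagonal blocks of this projection are even in the slope of $S$ and the other blocks are odd. At slope zero the projection is independent of that metric. This gives the last two error terms.

If instead the derivatives vanish at the point, take half the trace on $S$ of the Lie derivative of $g$. Along $X$ this derivative is $-2\langle\nabla_X\mathrm{II},y\rangle$, plus a mixed horizontal–vertical term $O(\kappa|X||y|)$, plus $O(\kappa|X||y|^2)$. Along $Y$ it is $-2\langle\mathrm{II},Y\rangle$, plus a term linear in $y$, plus $O(\kappa|Y||y|^2)$. Since $\mathrm{II}$ and $\nabla\mathrm{II}$ are trace-free, (2.1) follows. Applying it to graphs identifies $\mathcal R$.

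Let $dV$ be the weight of $V$ computed with $g_0$. Since $d\|V\|=(1+O(\kappa|y|\tau^2+\kappa|y|^2))\,dV$, the right side of (2.1) integrates to zero against $dV$ for compactly supported fields, with an error of the same form.

Assume from now on:

**(S)** $V$ is stationary in $C_8$ and $|y|\le h$ on its support, with $h$ small. Put $L=\log(1/h)$.

By Allard compactness and the constancy theorem, $V$ is close in $C_7$ to $Q|\Sigma|$ for an integer $Q\le C$. Overlapping balls give the same integer, so this *multiplicity* is constant on connected regions at all scales above $Ch$. Assume $Q\ge1$ and define
$$\mu=\mathsf p_\#(\mathsf a\,dV),\qquad\mathbf t=\operatorname{tr}\mu,\qquad\nu=\mathsf p_\#dV-Q\,dx,\qquad\sigma=2\nu-\mathbf t.$$
For $X=X(x)$, (2.1) gives
$$\Big|\int\operatorname{div}X\,d\nu-\int\nabla X:d\mu\Big|\le C\kappa\int\big[|X|(\tau^2+|y|^2)+|\nabla X|(|y|\tau^2+|y|^2)\big]dV.\tag{2.2}$$
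It also gives $\Delta_V|y|^2\ge\tau^2-C|y|^2$. The Caccioppoli and mean value inequalities follow:
$$r^{2-m}\mathbf t(B_r)+\sup_{\operatorname{spt}V\cap C_r}|y|^2\le Cr^{-m}\int_{C_{2r}}|y|^2dV.\tag{2.3}$$

### 2.2 Lipschitz approximation

Fix a normal frame with derivative $O(\kappa)$, so that $y\in\mathbb R^k$. For a small constant $\delta_*$ and $x\in B_4$, put
$$\varrho(x)=\sup\{r\le1:\mathbf t(B_r(x))>\delta_*r^m\},\qquad\mathcal O=\{\varrho>0\},\qquad d=\operatorname{dist}(\cdot,B_4\setminus\mathcal O),$$
with $\sup\emptyset=0$. The set $\mathcal O$ is open, and $\varrho\le Ch^{2/m}$.

**Lemma 2.1** (Almgren; see also [5]). There is a $Q$-valued map $f$ on $B_4$ with $\operatorname{Lip}f\le C$ whose graph agrees with $V$ over $B_4\setminus\mathcal O$. Moreover $\operatorname{dist}(y,\operatorname{spt}f(x))\le Cd(x)$ on $\operatorname{spt}V\cap C_4$, and $\|V\|(C_r(x))\le Cr^m$ for $\varrho(x)\le r\le1$.

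*Proof.* A stationary integral varifold with horizontal tangent planes is a sum of horizontal planes. By compactness, applied after vertical translations, a cylinder $C_r(x)$ with bounded mass ratio and $\mathbf t(B_r(x))\le\delta_*r^m$ is close in $C_{0.9r}(x)$ to such a sum, in both measure and support.

Start at $r=1$ and halve $r$ while $r\ge\varrho(x)$. The number of planes remains $Q$, which preserves the mass bound. The $Q$-points $f_r(x)$ of their heights satisfy $\mathcal G(f_r(x),f_{r/2}(x))\le r$. They also satisfy $\mathcal G(f_r(x),f_r(x'))\le r$ when both are defined and $\operatorname{dist}(x,x')\le r/2$. Hence $f=\lim f_r$ exists and is Lipschitz off $\mathcal O$. Extend it to $B_4$.

The distance bound follows by using a nearest point outside $\mathcal O$. Off $\mathcal O$, the density of $V$ is close to the multiplicity in $f$, so the two agree almost everywhere. ∎

Define
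$$\mathbf e_0=\mathbf t+1_{\mathcal O}(dx+\mathsf p_\#dV),\qquad\mathbf e=\mathbf e_0+h^2L\,dx.$$
The area element of a sheet is $1+\tau^2/2+O(\tau^4)$. Thus
$$|\nu|+|\sigma|\le C\mathbf e_0,\qquad(|Df|^2+|\nabla d|^2)dx\le C\mathbf e,\qquad|\sigma|\le C\frac{d\mathbf e}{dx}\,\mathbf e\ \text{ off }\mathcal O.\tag{2.4}$$
Vitali's lemma gives, for every Borel set $E$,
$$\mathbf e_0(E)\le C\,\mathbf t\Big(E\cup\bigcup_{x\in E}B_{\varrho(x)}(x)\Big).\tag{2.5}$$
In particular $\mathbf e_0(B_4)\le Ch^2$.

For a nonempty set $\mathcal Y\subset\mathbb R^k$ of at most $Q$ points, put
$$u=u_{\mathcal Y}=\max_i\operatorname{dist}(f_i,\mathcal Y)+Cd.$$
Then $\operatorname{Lip}u\le C$, $|\nabla u|^2dx\le C\mathbf e$, and $\operatorname{dist}(y,\mathcal Y)\le u(x)$ on $\operatorname{spt}V$. Poincaré's inequality gives
$$|\langle u\rangle_{B_r}-\langle u\rangle_{B_{r/2}}|^2\le Cr^{2-m}\mathbf e(B_r).\tag{2.6}$$
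If $\mathbf e(B_r)\le cr^m$, then $d$ vanishes on half of $B_r$. In that case
$$\langle d^2\rangle_{B_r}\le Cr^{2-m}\mathbf e(B_r),\quad\text{and}\quad\langle u_{\mathcal Y}^2\rangle_{B_r}\le Cr^{2-m}\mathbf e(B_r)\ \text{ for some }\mathcal Y.\tag{2.7}$$

**Theorem 2.2 (signed excess).** Assume (S). For every $A$ and every $\phi$ supported in $B_1$ with $0\le\phi\le1$ and $\operatorname{Lip}\phi\le1$,
$$\int\phi\,d\sigma\le C_Ah^2L^{-A}.$$

## 3. Four lemmas

Put $\varphi(s)=(1-s^2)_+^4$ and $\chi(s)=-\varphi'(s)/s$. Given a centre $z$, let $\varphi_r=\varphi(\operatorname{dist}(z,\cdot)/r)$, and define $\chi_r$ likewise. For a measure $\zeta$, write $\zeta_r(z)=r^{-m}\int\varphi_r\,d\zeta$.

The first lemma lets us discard every point at which the averages of a signed measure are often negative.

**Lemma 3.1.** Let $|\zeta|\le C\mathbf e$. Let $\phi$ be supported in $B_r$, with $0\le\phi\le1$ and $\operatorname{Lip}\phi\le1/r$. For $0<\varepsilon<1/10$,
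$$\int\phi\,d\zeta\le\zeta^+(G)+C\varepsilon\,\mathbf e(B_{2r}),\qquad G=\Big\{z\in B_r:\int_0^{\varepsilon r}\frac{(\zeta_\rho(z))^-}{\mathbf e_\rho(z)}\frac{d\rho}\rho\le C_1\Big\},$$
where $C_1$ is independent of $\varepsilon$.

*Proof.* Let $\rho_j=2^{-j}\varepsilon r$ and $a_0=\phi+\varepsilon$ on $B_{2r}$. Given $a_j>0$ with $|\nabla a_j|\le a_j/\rho_j$, define
$$\theta_j(x)=\int_{\rho_{j+1}}^{\rho_j}\int_{B_r\cap\{\zeta_\rho<0\}}\rho^{-m}\varphi\Big(\frac{\operatorname{dist}(z,x)}\rho\Big)\frac{a_j(z)}{\mathbf e_\rho(z)}\,d\mathbf e(z)\frac{d\rho}\rho.$$
Covering by balls of radius $\rho/4$ gives $\int_{B_\rho(x)}d\mathbf e/\mathbf e_\rho\le C\rho^m$. Hence $\theta_j+\rho_j|\nabla\theta_j|\le Ca_j$. For a fixed small $c$, the function $a_{j+1}=a_j-c\theta_j$ is therefore positive and satisfies $|\nabla a_{j+1}|\le a_{j+1}/\rho_{j+1}$. By Fubini,
$$\int a_{j+1}d\zeta=\int a_jd\zeta+c\int_{B_r}a_j\int_{\rho_{j+1}}^{\rho_j}\frac{(\zeta_\rho)^-}{\mathbf e_\rho}\frac{d\rho}\rho\,d\mathbf e.$$
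Let $a_j\downarrow a$, and let $I(z)$ be the integral defining $G$. Then
$$\int a_0\,d\zeta\le\int a\,d\zeta^+-c\int_{B_r}aI\,d\mathbf e.$$
For large $C_1$, the set $B_r\setminus G$ contributes nonpositively. Since $a\le\phi+\varepsilon$, the lemma follows. ∎

**Lemma 3.2.** Let $F>0$ be Lipschitz on $[a,b+1]$ with $(\log F)'\ge-C_0$. On $[a,b]$, let $Y$ be Lipschitz and $\mathsf g\ge0$, with
$$\int_a^b\mathsf g\le C_0,\qquad Y'\ge-\mathsf gF,\qquad(C_0^{-1}-\mathsf g(t))F(t)\le Y(t)\le C_0F(t+1).$$
Then $F(a)\le K_0F(b+1)$, where $K_0=K_0(C_0)$.

*Proof.* Normalize $F(a)=1$. Take $J$ large, then $\theta<e^{-C_0}$ small, and suppose $F(b+1)<\theta^{J+1}$. For $0\le i\le J+1$, let $t_i$ be the last time at which $F=\theta^i$. Then $t_{i+1}\ge t_i+1$, and $F\le\theta^i$ after $t_i$.

For some $i<J$ we have $\int_{t_i}^{t_{i+1}}\mathsf g\le C_0/J$. Integrate $Y'$ from a point of $[t_i,t_i+1]$ at which $\mathsf g\le C_0/J$. This gives
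$$C_0\theta^{i+1}\ge Y(t_{i+1})\ge\big[(C_0^{-1}-C_0/J)e^{-C_0}-C_0/J\big]\theta^i,$$
which contradicts the choice of $J$ and $\theta$. ∎

Define the stopping radii $r_n(z)=\sup\{r\le1:\mathbf e_r(z)\ge2^{-n}\}$. For large $n$, (2.4) gives
$$|\sigma|\le C2^{-n}\mathbf e\quad\text{on }\{r_n=0\}.\tag{3.1}$$

**Lemma 3.3.** Let $\alpha_n\in(0,1]$ be nonincreasing. Suppose that for all $z\in G$ and $n'\le n\le n''$,
$$0<r_n(z)<1/100,\qquad\langle|Df|\rangle_{B_{3r_n(z)}(z)}\ge(\alpha_n2^{-n})^{1/2}.$$
Put $\Omega_n=\bigcup_{z\in G}B_{3r_n(z)}(z)$. Then
$$\mathbf e(G)\le C\exp\Big(-c\sum_{n'<n\le n''}\alpha_n\Big)\mathbf e(\Omega_{n''}).$$

*Proof.* Put $\theta_n=(\alpha_n2^{-n})^{1/2}$ and $m_n=\mathbf e(\Omega_n)$. A Vitali subfamily of the balls, with radii $\rho_i$, gives
$$\alpha_nm_n\le C\theta_n^2\sum_i\rho_i^m\le C\theta_n\int_{\Omega_n\cap\{|Df|\ge\theta_n/2\}}|Df|.$$
The sets $\Omega_n$ increase and $\theta_n$ decreases geometrically. Summing and using (2.4),
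$$S_n:=m_{n'}+\sum_{n'<i\le n}\alpha_im_i\le m_n+C\int_{\Omega_n}|Df|^2\le Cm_n.$$
Thus $S_{n-1}\le(1-c\alpha_n)S_n$. Iterate. ∎

### Mollification at a variable scale

Let $\mathcal F$ be a family of balls in $\mathbb R^m$ with bounded radii. For $\ell>0$ and small $\varepsilon>0$, put
$$\rho(x)=\max\Big\{\ell,\sup_{B_r(z)\in\mathcal F}(r-\varepsilon|x-z|)\Big\}.$$
This function is $\varepsilon$-Lipschitz. We smooth it by an arbitrarily small amount. With a standard mollifier $\eta$, set
$$\mathsf k(x',x)=\rho(x)^{-m}\eta\Big(\frac{x'-x}{\rho(x)}\Big),\qquad\mathcal K\zeta(x')=\int\mathsf k(x',x)\,d\zeta(x).$$
The operator $\mathcal K$ preserves the mass of positive measures. It has the following properties.

**(a)** No $B_r(z)\in\mathcal F$ has $r\ge2\rho(x)$ and $|x-z|\le4r$.

**(b)** Suppose a finite measure $\lambda$ satisfies $\lambda(B_r(z))\ge\Lambda r^{m-2}$ on $\mathcal F$. Let $\Omega$ be a union of balls of $\mathcal F$ with radii at least $\ell$. Then $\mathcal K$ moves all mass on $\Omega$ into the union $\Omega'$ of the $3/\varepsilon$-dilates of the balls of $\mathcal F$. By Vitali's lemma, $\mathcal H^{m-2}_\infty(\Omega')\le C\varepsilon^{2-m}\|\lambda\|/\Lambda$.

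**(c)** The adjoint $\mathcal K^*X(x)=\int X(x+\rho(x)\xi)\eta(\xi)d\xi$ satisfies $|D\mathcal K^*X-\mathcal K^*DX|\le C\varepsilon\|DX\|_\infty$.

**(d)** For $\zeta\ge0$, $\int\rho(x')^{-m}\zeta(B_{10\rho(x')}(x'))\,dx'\le C\|\zeta\|$.

We also use Allard's strong constancy lemma ([2]; [9, Lemma 4.3]). It says that positive measures $\theta_j$ of bounded mass, supported in a fixed ball, subconverge in total variation to an $L^1$ function if $D\theta_j=\operatorname{div}F_j+G_j$ with $\|F_j\|\to0$ and $\|G_j\|$ bounded. By contradiction, for every $\gamma>0$ there are $\gamma'>0$ and $C_\gamma$ such that
$$\theta(E)\le\gamma(\|\theta\|+\|G\|)+C_\gamma\|F\|\tag{3.2}$$
whenever $\theta\ge0$ is supported in the unit ball, $D\theta=\operatorname{div}F+G$, and $|E|\le\gamma'$.

**Lemma 3.4.** Put $S(P)=\frac12(\operatorname{tr}P)I-P$. Let $\mu_j$ be positive semidefinite matrix measures on $\mathbb R^m$ of bounded mass, with
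$$\Big|\int DX:dS(\mu_j)\Big|\le o(1)\|DX\|_\infty+C\|X\|_\infty\qquad(X\in C^1_c).$$
If $\mathcal H^{m-2}_\infty(\Omega_j)\to0$, then $\operatorname{tr}\mu_j(\Omega_j)\to0$.

*Proof.* Suppose $\operatorname{tr}\mu_j(\Omega_j)>\xi>0$ along a subsequence. We construct another such sequence, with the same $\xi$ and $C$, whose total variation in the Frobenius norm is smaller by a fixed amount. Repeating this finitely often gives a contradiction.

Drop the index $j$. We may assume that $\Omega$ is a finite union of balls $B_{r_i}(x_i)$ with $\delta=\sum r_i^{m-2}\to0$. Put $\lambda=\sum r_i^{m-2}\delta_{x_i}$. Let $\mathcal F$ consist of all balls with $\lambda(B_r)\ge\sqrt\delta\,r^{m-2}$. Take $\ell=\min r_i$ and let $\varepsilon\to0$ slowly. By (b) and (c), the pair $(\mathcal K\mu,\Omega')$ satisfies the same hypotheses, and $\operatorname{tr}\mathcal K\mu(\Omega')>\xi$.

Fix $x'$ with $\mathcal K\mu(x')\ne0$. Write $\rho=\rho(x')$, $\mathsf k=\mathsf k(x',\cdot)$ and $P=\mathcal K\mu(x')/|\mathcal K\mu(x')|$. Let $W$ be spanned by eigenvectors for the $m-2$ smallest eigenvalues of $P$. These eigenvalues are at most $\operatorname{tr}P/3$, so $S(P)|_W\ge1/6$.

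By (a), every $B_{r_i}(x_i)$ meeting $B_{2\rho}(x')$ has its centre in $B_{4\rho}(x')$, and this last ball is not in $\mathcal F$. The projection of $\Omega\cap B_{2\rho}(x')$ to $W$ therefore has measure at most $C\sqrt\delta\rho^{m-2}$.

By Hahn–Banach, $\operatorname{div}S(\mu)=\operatorname{div}F_0+G_0$ with $\|F_0\|\to0$ and $\|G_0\|\le C$. Test this with $\mathsf k\,(X\circ\pi_W)$, where $X:W\to W$, and write $\mu=\vec\mu|\mu|$. Since $S(P)|_W$ is invertible, the measure $\theta=(\pi_W)_\#(\mathsf k|\mu|)$ satisfies $D\theta=\operatorname{div}F+G$, where
$$\|F\|\le C\int\mathsf k\big(|\vec\mu-P|\,d|\mu|+d|F_0|\big),\qquad\|\theta\|+\rho\|G\|\le C\rho^{-m}(|\mu|+|F_0|+|G_0|)(B_{2\rho}(x')).$$
Apply (3.2) at scale $2\rho$ and integrate in $x'$. Use (d) and the identity
$$\int\mathsf k\,|\vec\mu-P|^2d|\mu|=2\big(\mathcal K|\mu|(x')-|\mathcal K\mu(x')|\big).$$
The result is
$$\xi\le C\gamma+C_\gamma\big(\|\mu\|-\|\mathcal K\mu\|\big)^{1/2}+o(1).$$
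Choosing $\gamma$ small gives the required decrease. ∎

## 4. Proof of the signed excess theorem

Fix a centre $z$. Primes denote derivatives in $t=\log r$. With $w=\frac12\nabla\operatorname{dist}(z,\cdot)^2$, put
$$F=r^2\mathbf e_r,\qquad D=2r^2\nu_r,\qquad s=\sigma_r/\mathbf e_r,\qquad R=r^{-m}\int\chi_r\,d\mu(w,w).$$
Then $(\log F)'\ge2-m$, $|D|\le CF$ and $D=r^2\mathbf t_r+sF$. Taking $X=\varphi_rw$ in (2.2) gives
$$D'\ge2sF+2R-C_2\big(r+h+h^2/\mathbf e_r\big)F(t+1).\tag{4.1}$$

Next take $Y=\phi(x)\nabla\psi(y)$ in (2.1). Here $\phi$ is supported in $B_r$ with $|\phi|+r|\nabla\phi|\le C$, and $|D^2\psi|\le C$. We obtain
$$\Big|\int\big(\phi\,D^2\psi:\mathsf c+\nabla\psi\cdot\mathsf b\nabla\phi\big)dV\Big|\le C\int_{C_r}(\tau+h)\big(h+(1+h/r)|\nabla\psi|\big)dV.\tag{4.2}$$

### 4.1 A qualitative bound

**Proposition 4.1.** For every small $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $x_0\in B_2$, $h,r\le\delta$, and $\mathbf e(B_\rho(x_0))\le\delta\rho^m$ for $r\le\rho\le2$. Then, for $\phi$ as in Lemma 3.1 on $B_r(x_0)$,
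$$\int\phi\,d\sigma\le C\varepsilon\,\mathbf e(B_{2r}(x_0)).$$

*Proof.* We choose $n'$, then $n''$, then $\delta$. Apply Lemma 3.1 to $\sigma-\varepsilon\mathbf e$. On the resulting set $G$ we have $\int_{-\infty}^{\log\varepsilon r}(s-\varepsilon)^-dt\le C_1$.

Let $\eta=r+h+C/L$, which bounds the bracket in (4.1) at all smaller radii. Let $\gamma=c\varepsilon$. For $z\in G$, Lemma 3.2 applies to
$$e^{-\gamma t}F,\qquad Y=e^{-\gamma t}\Big(D+2C_2\eta\int_t^{t+1}F\Big),\qquad\mathsf g=2(s-\varepsilon)^-.$$
It gives
$$F(t')\le C_\varepsilon e^{-\gamma(t-t')}F(t+1)\qquad(t'\le t\le\log\varepsilon r).\tag{4.3}$$

Let $G_1$ consist of the $z\in G$ with $r_{n'}(z)>0$ such that $\mathbf e(G\cap B_\rho(z))\ge\varepsilon\,\mathbf e(B_\rho(z))$ for all $\rho\le\varepsilon r$. By Besicovitch's theorem and (3.1), $|\sigma|(G\setminus G_1)\le C\varepsilon\,\mathbf e(B_{2r})$ if $n'$ is large.

Fix $z\in G_1$ and $n'\le n\le n''$. For small $\delta$ we have $\rho:=r_n(z)\le\varepsilon r/100$. Put $\omega=2^{-n/2}\rho$, and choose $\mathcal Y$ by (2.7) on $B_{2\rho}(z)$.

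At every $z'\in G\cap B_\rho(z)$, summing (2.6) with the help of (4.3) gives $u(z')\le C_\varepsilon\omega$. The definition of $r_n$ gives $\varrho(z')\le\rho/10$. Since $\delta_*\varrho^m\le\mathbf t(B_\varrho(z'))$, (4.3) improves this to $\varrho(z')\le C_\varepsilon\omega$. Hence (2.5) yields
$$\mathbf t\big(B_{2\rho}(z)\cap\{u\le C_\varepsilon\omega\}\big)\ge c\varepsilon2^{-n}\rho^m.$$

Use (4.2) with a cutoff between $B_{2\rho}$ and $B_{3\rho}$ and with the convex function
$$\psi(y)=\omega\sum_{a\in\mathcal Y}(\omega^2+|y-a|^2)^{1/2}.$$
It has $|\nabla\psi|\le Q\omega$, and $D^2\psi\ge c_\varepsilon I$ within distance $C_\varepsilon\omega$ of $\mathcal Y$. Therefore
$$c_\varepsilon2^{-n}\le C2^{-n/2}\big(\langle|Df|\rangle_{B_{3\rho}}+2^{-n}\big)+o(1)\qquad(\delta\to0).$$
For large $n'$ and small $\delta$, Lemma 3.3 applies to $G_1$ with a constant $\alpha_n=c_\varepsilon'$. Taking $n''-n'$ large gives $\mathbf e(G_1)\le\varepsilon\,\mathbf e(B_{2r})$. ∎

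### 4.2 Height relative to several centres

For a set $\mathcal Y$ as in Section 2, let $\operatorname{sep}\mathcal Y$ be the least distance between its points, or $\infty$ if it has one point. Put
$$\psi(y)=\Big(\sum_{a\in\mathcal Y}|y-a|^{-2}\Big)^{-1}.$$
This smooth function is comparable to $\operatorname{dist}(y,\mathcal Y)^2$. It satisfies $|\nabla\psi|^2\le4\psi$ and $|D^2\psi|\le C$. Moreover $D^2\psi\to2I$ as $\operatorname{dist}(y,\mathcal Y)/\operatorname{sep}\mathcal Y\to0$.

Using Lebesgue measure in normal coordinates at $z\in B_1$, define
$$H=r^{-m}\int\chi_r\sum_i\psi(f_i),\qquad N=F/H\in(0,\infty].$$
Differentiation gives
$$H'=r^{-m}\int\chi_r\sum_i\nabla\psi(f_i)\cdot Df_i\,w,\qquad|(\sqrt H)'|\le C\sqrt{F(t+1)}.\tag{4.4}$$

Let $n_1=\lfloor L^{8^{-Q}}\rfloor$. Call $r$ *$K$-controlled* if, for some $n\in[n_1,L]$,
$$2^{-n}/K\le\mathbf e_r\le2^{-n_1},\qquad\mathbf e_{r'}\le K\mathbf e_r\ \ (r\le r'\le1),\qquad H\le KnF,\qquad(\operatorname{sep}\mathcal Y)^2\ge n^5F/K.$$
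For small $h$, such a radius satisfies $r\le h^{1/m}$ and $\mathbf e_r\ge h$.

**Lemma 4.2.** At $K$-controlled radii the following hold, uniformly as $h\to0$. The constants $c,C$ are independent of $K$.

1. $\mathbf t_r\ge c\,\mathbf e_r$.
2. $|H'|\le CF$ and $4(H+o(F))R\ge(H')^2-o(F^2)$.
3. For every $\xi>0$ there is $\varepsilon=\varepsilon(\xi,K)>0$ such that $|H'-2r^2\mathbf t_r|\le\xi F$ whenever $h\le\varepsilon$ and $s\ge-\varepsilon$.

*Proof.* We have $\varrho=o(r)$ on $B_{2r}$. Applying (2.5) to the superlevel sets of $\varphi_r$ proves (1).

By Poincaré's inequality, $\langle u^2\rangle_{B_{2r}}\le C_K(H+F)\le C_KnF=o(r^2)$. Since $u$ is Lipschitz, $\sup_{B_{2r}}u=o(r)$. Put $J=r^{-m}\int\chi_r\nabla\psi\cdot\mathsf bw\,dV$.

On a sheet over the complement of $\mathcal O$ we have $\mathsf b\,dV=(Df_i+O(\tau^2+h))dx$. The contributions of $\mathcal O$ to $H$, $H'$ and $J$ are $o(F)$, because $u=o(r)$. Together with (4.2), this gives
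$$r^{-m}\!\int\chi_r\psi\,dV=H+o(F),\qquad H'=J+o(F)=r^{2-m}\!\int\varphi_rD^2\psi:\mathsf c\,dV+o(F).\tag{4.5}$$
Cauchy–Schwarz and $\mathsf b^T\mathsf b\le\mathsf a$ now prove (2).

For (3), consider any sequence with $h\to0$ and $s^-\to0$. Rescale to $r=1$ in normal coordinates, and put $E=\mathbf e_r$ and $\lambda=\log(1/E)$. Then $\lambda\to\infty$ and $\lambda\le n$. Set $\ell=\lambda\sqrt E$. Let $\mathcal F$ consist of the balls $B_{r'}(x)$ with
$$x\in B_2,\qquad\ell\le r'\le1,\qquad\mathbf e(B_{r'}(x))\ge\lambda E\,r'^{m-2},$$
and let $\Omega$ be their union.

For $x\in B_1\setminus\Omega$, sum (2.6) over the $O(\lambda)$ scales down to $\ell$, and then use the Lipschitz bound. This gives
$$u(x)\le C_Kn^{3/2}\sqrt E=o(\operatorname{sep}\mathcal Y).$$
So $D^2\psi=2I+o(1)$ on $\operatorname{spt}V$ over $B_1\setminus\Omega$. By (4.5), it remains to prove
$$\int_\Omega\varphi_1\,d\mathbf t=o(E).\tag{4.6}$$

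Form $\mathcal K$ from $\mathcal F$, $\ell$ and $\varepsilon=\lambda^{-1/(2m)}$. Then $\sup\rho\to0$, and $\mathcal H^{m-2}_\infty(\Omega')\to0$ by (b). By (a) and $K$-control, every ball about $x'\in B_1$ of radius $r'\ge2\rho(x')$ has $\mathbf e$-measure $o(r'^m)$. Proposition 4.1 therefore applies to a multiple of $\mathsf k(x',\cdot)$. With (d), it gives $\int_{B_1}(\mathcal K\sigma)^+=o(E)$.

On the other hand, $\int\varphi_1\mathcal K\sigma=sE+o(E)\ge-o(E)$. Hence $\int\varphi_1|\mathcal K\sigma|=o(E)$.

Now $\nu I-\mu=S(\mu)+\frac12\sigma I$. By (2.2) and (c), the measures $E^{-1}\varphi_1\mathcal K\mu$ satisfy the hypothesis of Lemma 3.4. Their mass on $\Omega'$ tends to zero, which proves (4.6). ∎

### 4.3 Proof of Theorem 2.2

Fix $A\ge1$ and take $h$ small depending on $A$. The constants $c,C,K$ below are independent of $A$.

Apply Lemma 3.1 to $\sigma$, with $r=1$ and $\varepsilon=h^{1/(2m)}$. By (3.1), and since $\mathbf e(B_4)\le Ch^2L$, it suffices to prove
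$$\mathbf e(G\cap\{r_{n_1}>0\})\le CL^{-cA}\mathbf e(B_4).\tag{4.7}$$
Fix $z$ in this set and write $t_n=\log r_n(z)$. Over all scales used below, $\int s^-dt\le C_1$.

**Step 1: the frequency persists until two centres merge.** We claim that there is $K$ with the following property. Let $n_1\le n\le L$, and suppose $N(t^0)\ge A/n$ for some $t^0\in[t_{n_1},t_n]$. Then one of the following holds:

- **(I)** $N(t_n)>A/(Kn)$ and $(\operatorname{sep}\mathcal Y)^2>n^5F(t_n)$.
- **(II)** At some $t\in[t^0,t_n]$, $N(t)\ge A/(Kn)$ and $(\operatorname{sep}\mathcal Y)^2\le n^5F(t)$.

Suppose both fail. Then $N(t_n)\le A/(Kn)$. Let $a$ be the last time before $t_n$ at which $N=A/n$. Let $b$ be the first time after $a$ at which $N=A/(Kn)$.

On $[a,t_n]$, (4.4) and the definition of $r_n$ show that $v=\sqrt H$ satisfies
$$|v'(t)|\le C\sqrt{A/n}\;v(\min\{t+1,t_n\}).$$
Let $\Gamma$ be the supremum of $v(t')/v(t)$ over $a'\le t\le t'\le\min\{t+1,t_n\}$. Integration gives $1-1/\Gamma\le C\sqrt{A/n}\,\Gamma$. As $a'$ decreases from $t_n$ to $a$, $\Gamma$ varies continuously from $1$ and cannot reach $2$. Consequently $|(\log H)'|\le1$ on $[a,t_n]$.

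For $t\in[a,b]$ and $t\le t'\le t_n$, it follows that $F(t')\le Ke^{t'-t}F(t)$. Equivalently, $\mathbf e_{r'}\le K(r/r')\mathbf e_r$. Taking $t'=t_n$ shows that $b-a\le n$. Together with the failure of (II), this also shows that every $t\in[a,b]$ is $K$-controlled.

On $[a,b]$, write $H'=2(D-sF)+\Xi F$. By (4.1) and Lemma 4.2(2),
$$H\Big(\frac DH\Big)'\ge2sF+\frac{H'}H\Big(\frac{H'}2-D\Big)-o(NF)-C_Kh^{1/m}F.$$
Since $|H'/H|\le CN\le1$, we obtain $(D/H)'\ge-\mathsf gN$, where
$$\mathsf g=3s^-+\frac{CA}n\big(|\Xi|+o(1)\big)+C_Kh^{1/m}.$$
Always $|\Xi|\le C$. By Lemma 4.2(3), $|\Xi|\le1/A$ outside a set of length at most $C_1/\varepsilon(1/A,K)$. For small $h$ we thus have $\int_a^b\mathsf g\le C$, with $C$ independent of $A$ and $K$.

Lemma 4.2(1) gives $(c-s^-)N\le D/H\le CN$. Apply Lemma 3.2 to $N$, extended as a constant after $b$, and to $Y=D/H$. It gives $N(a)\le K_0N(b)$, with $K_0$ independent of $A$ and $K$. The choice $K=2K_0$ is a contradiction.

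**Step 2: there are fewer than $Q$ mergers.** Put $n_{i+1}=n_i^8$, so that $n_{Q+1}\le L$. Consider the statement

**(P$_i$)** For some $\mathcal Y$ with at most $Q+1-i$ points, $N\ge n_i^{-6}$ at some time in $[t_{n_1},t_{n_i}]$.

By (2.7), (P$_1$) holds. Given (P$_i$), Step 1 applies to every $n\in[n_i^7,n_i^8]$. If (II) occurs for one such $n$, delete one point of a closest pair in $\mathcal Y$. At that time the new height is at most
$$C\big(H+(\operatorname{sep}\mathcal Y)^2\big)\le n_{i+1}^6F,$$
so (P$_{i+1}$) holds. Alternative (II) is impossible for a single point. Hence, for some $i\le Q$ and some $\mathcal Y$, (I) holds for all $n\in[n_i^7,n_i^8]$.

**Step 3: a reverse Hölder inequality.** For these $n$, (4.4) shows that every $t\in[t_n,t_n+1]$ is $C$-controlled and satisfies $H\le C(n/A)F$. By Lemma 4.2 there is $\varepsilon_0>0$, independent of $A$, such that $H'\ge cF$ at such a time whenever $s\ge-\varepsilon_0$.

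Divide $[n_i^7,n_i^8]$ into $\lceil2C_1/\varepsilon_0\rceil$ ranges $[n',n'']$ of equal logarithmic length, up to rounding. Since $t_{n+1}-t_n\ge(\log2)/m$, the intervals $[t_{n'},t_{n''}+1]$ overlap at most twice. On one of them, $\int s^-\le\varepsilon_0$. For each $n$ in that range, choose $t\in[t_n,t_n+1]$ with $H'\ge cF$.

Rescale to $r=1$ and put $E=2^{-n}$. By (4.4), the Sobolev–Poincaré inequality and interpolation,
$$\begin{aligned}cE\le\int_{B_1}u|Df|&\le\langle u\rangle\|Df\|_1+\|u-\langle u\rangle\|_{\frac{2m}{m-2}}\|Df\|_{\frac{2m}{m+2}}\\&\le C\sqrt{nE/A}\,\|Df\|_1+CE^{1-1/m}\|Df\|_1^{2/m}.\end{aligned}$$
Thus $\|Df\|_1^2\ge c(A/n)E$.

This is the hypothesis of Lemma 3.3 with $\alpha_n=cA/n$. Over the chosen range, $\sum\alpha_n\ge cA\log L$. There are boundedly many possible ranges, and they do not depend on $z$. Grouping the points by their range and applying Lemma 3.3 proves (4.7). ∎

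## 5. Three balls and fitted minimal submanifolds

For $p\in\operatorname{spt}V$, let $\mathcal M(p,r)$ be the class of connected, properly embedded minimal $m$-submanifolds of $\mathbf B_r(p)$ that meet $\mathbf B_{\kappa r}(p)$ and satisfy
$$\sum_{i=0}^8r^{i+1}\sup|\nabla^i\mathrm{II}|\le\kappa.$$
They are nearly flat graphs. Define
$$\mathsf h(p,r)=\min\Big\{\kappa^2r,\inf_{\Sigma\in\mathcal M(p,r)}\mathsf h_\Sigma(p,r)\Big\}.$$
If $\Sigma\in\mathcal M(p,r)$, $p'\in\operatorname{spt}V$ and $\mathbf B_{r'}(p')\subset\mathbf B_r(p)$, then restricting $\Sigma$ gives
$$\mathsf h(p',r')\le C\,\mathsf h_\Sigma(p',r').\tag{5.1}$$
If $\mathsf h(p,r)=0$, compactness and the constancy theorem show that $p$ is regular. By the implicit function theorem, every plane in normal coordinates at $p$ lies within $O(r^2)$ of a member of $\mathcal M(p,r)$ as $r\to0$.

Let $\Sigma\in\mathcal M(p,1)$, and let $o\in\Sigma$ be nearest to $p$. On $\Sigma$ put
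$$\rho=\operatorname{dist}_M(o,\cdot),\qquad a=|\nabla\rho|^2,\qquad w=\rho\nabla\rho/a.$$
Then $|a-1|+\rho|\nabla a|+|\nabla w-I|+\rho|\nabla^2w|\le C\kappa\rho$. From now on $\varphi_r=\varphi(\rho/r)$ and $\chi_r=\chi(\rho/r)$, and
$$T=r^{2-m}\!\int\varphi_r\,d\mathbf t,\qquad D=2r^{2-m}\!\int\varphi_r\,d\nu,\qquad Z=T-D,$$
$$H=r^{-m}\!\int a\chi_r|y|^2dV,\qquad J=2r^{-m}\!\int a\chi_r\,y\cdot\mathsf bw\,dV,\qquad R=r^{-m}\!\int a\chi_r\,d\mu(w,w).$$

Let $\beta\ge1$ and $q=1-1/(4\beta)$. Suppose $|y|\le\bar h$ over $\{\rho<r/q\}$, with $\beta\bar h/r$ small. Applying (2.3)–(2.5) on balls of radius $cr/\beta$ gives
$$H\le C\bar h^2,\qquad r^{2-m}(\mathbf t+|\nu|)(\{\rho<r\})\le C\beta^2\bar h^2.\tag{5.2}$$
Use (2.1) with $X=a\chi_r|y|^2w$, with $Y=\varphi_ry$, and with $X=\varphi_rw$. For $\mathcal E=\beta^2\bar h^3/r$ we get
$$\begin{gathered}H'=J+O(\kappa rH+\mathcal E),\qquad J=2T+O(\kappa rH+\mathcal E),\qquad J^2\le4HR,\\D'=-2Z+2R+r^{2-m}\!\int\varphi_r(\operatorname{div}w-m)\,d\sigma+O\big(\kappa r(T+H)+\mathcal E\big).\end{gathered}\tag{5.3}$$

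**Lemma 5.1 (three balls).** Fix $0<\vartheta<1/10$, and take $\kappa$ and $h$ small depending on $\vartheta$. Let $\Sigma\in\mathcal M(p,1)$, and suppose that $\mathsf d(r):=\mathsf h_\Sigma(p,r)$ satisfies $\mathsf d(1)\le h$. Let $1+4\vartheta\le\beta\le L^3$ and $\Psi(r)=\beta(\log r-\vartheta r)$. Then, for $h^{1/4}\le r_0\le r\le1$,
$$e^{-\Psi(r)}\mathsf d(r)\le C_\vartheta\beta^C\big(e^{-\Psi(r_0)}\mathsf d(r_0)+e^{-\Psi(1)}\mathsf d(1)\big).$$

*Proof.* Let $\Gamma$ be the supremum of the left side and $\Gamma_0$ the bracket on the right. For $r\in[q^2r_0,q^2]$ we may take $\bar h=\mathsf d(r/q^2)\le Ce^{\Psi(r)}\Gamma$. Enlarge $\mathcal E$ to $L^{-A}\bar h^2$, with $A=3m+20$.

Apply Theorem 2.2, with a larger exponent, on balls of radius $cr/\beta$. Summing with a partition of unity gives $r^{2-m}\int\phi\,d\sigma\le\mathcal E$ for every $\phi\ge0$ supported in $\{\rho\le r\}$ with $\phi+r|\nabla\phi|\le C$. In particular $Z\ge-\mathcal E$. Testing with $\varphi_r(C\kappa r\pm(\operatorname{div}w-m))$ bounds the integral term in (5.3) by $C\kappa r|Z|+\mathcal E$.

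Put $b=\beta(1-\vartheta r)\ge1+2\vartheta$, and define
$$W=e^{-2\Psi}(D-bH),\qquad Y=e^{-2\Psi}H,\qquad P=R-bJ+b^2H.$$
From $J^2\le4HR$ we get $P\ge0$ and $(J/2-bH)^2\le HP$. Hence $T\le C\beta H+P+C\mathcal E$. By (5.3),
$$e^{2\Psi}W'=2(b-1)Z+2P+\vartheta\beta rH+O\big(\kappa r(T+|Z|+\beta H)+\beta\mathcal E\big).$$
For $\kappa\ll\vartheta$, this is at least $\vartheta(|Z|+\beta rH/2)-C\beta\mathcal E$. Also $e^{2\Psi}(Y'-2W)=2Z+O(\kappa rH+\mathcal E)$. With $\varepsilon=CL^{3-A}\Gamma^2$ we conclude that
$$W'\ge-\varepsilon,\qquad|Y'-2W|\le C_\vartheta(W'+\varepsilon).$$

The $t$-interval has length at most $L$. From a point where $W\ge0$, integrate to the upper endpoint. From a point where $W<0$, integrate to the lower endpoint. Using (5.2) at the endpoints, both cases give
$$Y\le C_\vartheta(\beta^2\Gamma_0^2+L^2\varepsilon).$$
By (2.3), $\mathsf d(q^2r)^2\le C\beta^{m+3}H$. Radii above $q^4$ are controlled directly by $\Gamma_0$. Therefore
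$$\Gamma^2\le C_\vartheta\beta^{m+5}\Gamma_0^2+C_\vartheta L^{3m+14-A}\Gamma^2,$$
and the last term is absorbed. ∎

The next lemma produces one minimal submanifold that is nearly optimal over a long range of scales. Put $c_*=1/(10m+20)$.

**Lemma 5.2 (fitting).** Let $\Sigma\in\mathcal M(p,1)$ with $\mathsf h_\Sigma(p,1)\le h$, where $h$ is small depending on $\kappa$. Let $L^{-2}\le\varsigma\le1/2$. There is $\Sigma'\in\mathcal M(p,1-\varsigma)$ with $\mathsf h_{\Sigma'}(p,1-\varsigma)\le C\varsigma^{-C}h$ such that
$$\mathsf h_{\Sigma'}(p',(1-\varsigma)r)\le C\big(\mathsf h(p',r)+rh^{1+c_*}\big)\tag{5.4}$$
whenever $p'\in\operatorname{spt}V$, $\mathbf B_r(p')\subset\mathbf B_{1-\varsigma}(p)$ and $r\ge h^{c_*}$.

*Proof.* Write $\Pi$ for any bound of the form $C\varsigma^{-C}$. Define the average $\bar y$ by $(\bar y,Y)=Q^{-1}\int y\cdot Y(x)\,dV$. Apply (2.1) to $Y(x)$ and to the horizontal field $(\nabla Y)^Ty$, and subtract. This gives
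$$|(\bar y,\mathcal JY)|\le\Pi h^2\|Y\|_{C^2}$$
for $Y$ supported in $\Omega=\Sigma\cap\mathbf B_{1-\varsigma/8}$.

Since $\kappa$ is small, $\mathcal J$ has a Dirichlet inverse on $\Omega$. Let $\zeta$ be a cutoff in $\Omega$ equal to one on $\mathbf B_{1-\varsigma/4}$. Define a distribution $v_0$ by $(v_0,Y)=(\bar y,\mathcal J(\zeta\mathcal J^{-1}Y))$. Schauder estimates give $|(v_0,Y)|\le\Pi h^2\|Y\|_{C^1}$.

The difference $v=\bar y-v_0$ is a Jacobi field where $\zeta=1$. Interior estimates give $\|v\|_{C^{12}}\le\Pi h$ on $\Sigma\cap\mathbf B_{1-\varsigma/2}$. On this domain the contraction principle gives a minimal graph $v'$ with the same boundary values and $|v'-v|\le\Pi h^2$. In the interior, $\|v'\|_{C^{10}}\le\Pi h$.

Let $\Sigma'$ be the part of this graph in $\mathbf B_{1-\varsigma}(p)$. Its curvature sum is at most $(1-\varsigma)\kappa+\Pi h\le\kappa$. Thus $\Sigma'\in\mathcal M(p,1-\varsigma)$, and the first height bound holds.

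For (5.4), put $h''=2\mathsf h(p',r)+h^2$. By the first bound we may assume $h''\le\Pi h$. Choose $\Sigma''\in\mathcal M(p',r)$ of height at most $h''$. Every point of $\Omega$ is within $Ch$ of $\operatorname{spt}V$, because the multiplicity is positive. Hence, in $\mathbf B_{(1-\varsigma/4)r}(p')$, $\Sigma''$ is a graph $v''$ over $\Sigma$ with $|v''|\le\Pi h$. Both surfaces are minimal, so $|\nabla v''|\le\Pi h/r\le h^{1-2c_*}$ in $\mathbf B_{(1-\varsigma/2)r}(p')$. Now
$$Q\int(v-v'')\cdot Y\,dx=\int(y-v'')\cdot Y\,dV+\int v''\cdot Y\,d\nu-Q(v_0,Y).$$
Take $Y$ to be a bump of unit mass and radius $\eta=h^{5c_*}$. At its centre,
$$|v-v''|\le Ch''+C\eta h^{1-2c_*}+\Pi h^2\eta^{-m-1}\le Ch''+Ch^{1+3c_*}.$$
This proves (5.4). ∎

## 6. Doubling at singular points

Fix $\alpha\in(0,1)$. Put $\delta_0^2=c_*/20$, $c_0=\alpha\delta_0^2/2$ and $\vartheta=c_0/100$. Fix $\kappa$ accordingly. Constants may now depend on $\alpha$.

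In this section $t=-\log r$ is large. For $p\in\operatorname{Sing}V$, put
$$\mathcal L(t)=\mathcal L_p(t)=-\log\big(\mathsf h(p,r)/r\big)<\infty.$$
By (5.1),
$$\mathcal L(t')\ge\mathcal L(t)-(t'-t)-C\qquad(t'\ge t).\tag{6.1}$$
For $0<\delta\le\delta_0$, put $\Delta(\lambda)=\delta\sqrt\lambda+\delta^2\lambda$ and $t^+=t+\Delta(\mathcal L(t))$. Call $t$ *$\delta$-slow* if $\mathcal L(t^+)\le(1+c_0)\mathcal L(t)$.

**Lemma 6.1.** There is $\lambda_0$, independent of $\delta$ and $p$, with the following property. If $t$ is $\delta$-slow, $\lambda:=\mathcal L(t)\ge\lambda_0$ and $\Delta(\lambda)\ge1/\lambda$, then $t^+$ is $\delta$-slow.

*Proof.* Suppose not. Put $\Delta=t^+-t$, $\Delta_1=t^{++}-t^+$ and $\lambda'=\mathcal L(t^+)/(1+c_0)$. Then $\lambda/2\le\lambda'\le\lambda$, $\Delta\le2\delta_0^2\lambda$ and $\Delta_1\le2\Delta$.

Rescale $e^{-t}$ to one, and apply Lemma 5.2 with $h=2e^{-\lambda'}$ and $\varsigma=L^{-2}$. By (5.1) and (5.4), the height $\mathsf d$ over the fitted surface satisfies
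$$\begin{gathered}\mathsf d(1-\varsigma)\le\lambda^Ce^{-\lambda'},\qquad\mathsf d(e^{-\Delta})\ge ce^{-\Delta-(1+c_0)\lambda'},\\\mathsf d\big((1-\varsigma)e^{-\Delta-\Delta_1}\big)\le Ce^{-\Delta-\Delta_1-(1+c_0)^2\lambda'}.\end{gathered}$$
Put $\tilde\Delta=\Delta-\vartheta\min\{\Delta,1\}-2\varsigma$. Define $\beta$ by $\beta\tilde\Delta=\Delta+c_0\lambda'+C_3\log\lambda$, with $C_3$ large. Then $1+\alpha/8\le\beta\le C\lambda^2$.

Apply Lemma 5.1 to these three radii. The choice of $\beta$ absorbs the term from the largest one. What remains gives
$$(\beta-1)\Delta_1\ge c_0(1+c_0)\lambda'-C\log\lambda.$$
Since $(\beta-1)\tilde\Delta\le c_0\lambda'+C\log\lambda$, we obtain
$$\Delta_1\ge(1+c_0)\Delta-2\vartheta\min\{\Delta,1\}-C\Delta\frac{\log\lambda}\lambda.$$
Put $x=\delta\sqrt\lambda$. Slowness of $t$ gives $\Delta_1\le(1+c_0)\Delta-c_0x/2$. Also $\min\{\Delta,1\}\le2x$ and $\Delta\le2x\sqrt\lambda$. Hence $c_0/2\le4\vartheta+C\lambda^{-1/2}\log\lambda$, which is false for large $\lambda$. ∎

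**Corollary 6.2.** If $t_*$ is large and $\mathcal L_p(t)\ge\alpha t$ for all $t\ge t_*$, then no $t\ge t_*$ is $\delta_0$-slow.

*Proof.* Otherwise all iterates $t_{i+1}=t_i^+$ are slow. Then $\mathcal L(t_{i+1})-\mathcal L(t_i)\le\frac\alpha2(t_{i+1}-t_i)$ for all $i$, which contradicts the hypothesis. ∎

**Proposition 6.3.** For each $p\in\operatorname{Sing}V$ there is $C_p$ such that $\mathcal L(T+1)\le\mathcal L(T)+C_p$ whenever $T\ge C_p$ and $\mathcal L(T)\ge C_p$.

*Proof.* We first find $\delta=\delta(p)$ such that, for every such $T$, there is $t$ with $t$ and $t^+$ both $\delta$-slow and $t^+\le T<t^{++}$.

*Case 1: $\mathcal L\to\infty$.* Put $\lambda_i=(1+c_0/3)^i$ and $\bar t_i=\sup\{t:\mathcal L(t)\le\lambda_i\}$. Then $\bar t_i\to\infty$. Since $\sum\lambda_i^{-1/2}<\infty$, there are arbitrarily large $i$ and points $t'>\bar t_i+2\lambda_i^{-1/2}$ with $\mathcal L(t')\le\lambda_{i+1}$.

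Set $t_0=t'-\lambda_i^{-1/2}$ and $\delta=\lambda_i^{-3/2}$. We have $\mathcal L>\lambda_i$ on $[t_0,\infty)$. By (6.1), $\mathcal L\le\lambda_{i+1}+C$ on $[t_0,t']$. Thus $t_0$ is $\delta$-slow, and Lemma 6.1 applies to all its iterates.

*Case 2: $\liminf\mathcal L<\infty$.* Take $\delta=\delta_0$ and a large $\lambda_*>\max\{\lambda_0,\liminf\mathcal L\}$. Let $\bar t=\sup\{t\le T:\mathcal L(t)\le\lambda_*\}$, which tends to infinity with $T$. We claim that, for every fixed $S$, $\mathcal L\le3\lambda_*$ on $[\bar t,\bar t+S]$ once $T$ is large.

Otherwise a tangent cone along these scales lies, in $\mathbf B_1$, within $\varepsilon=e^{-3\lambda_*}$ of a nearly flat graph of bounded curvature. In $\mathbf B_{\sqrt\varepsilon}$ it lies within $C\varepsilon$ of a plane. By homogeneity it lies within $C\sqrt\varepsilon$ of that plane in $\mathbf B_2$. This forces $\mathcal L\ge\frac32\lambda_*-C>\lambda_*$ near $\bar t$, a contradiction.

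In particular $T>\bar t+S$ if $\mathcal L(T)>3\lambda_*$. Each step that is not slow multiplies $\mathcal L$ by more than $1+c_0$. So one of a bounded number of iterates of $\bar t+1$ is slow. Lemma 6.1 propagates slowness up to $T$.

*Conclusion.* Let $\lambda=\mathcal L(t)$. By slowness and (6.1), $\lambda$ is large when $\mathcal L(T)$ is, and
$$\mathcal L(T)\le(1+c_*/2)\lambda,\qquad\delta^2\lambda\le T-t\le6\delta_0^2\lambda.$$
Rescale $e^{-t}$ to one and fit with $h=2e^{-\lambda}$ and $\varsigma=1/2$. For $r=e^{t-T}$,
$$\mathsf d(1/2)\le Ch,\qquad\mathsf d(r)\ge cre^{-\mathcal L(T)},\qquad\mathsf d(r/2e)\le Cr\big(e^{-\mathcal L(T+1)}+h^{1+c_*}\big).$$
Lemma 5.1 with $\beta=1+\delta^{-2}$ gives
$$e^{-\mathcal L(T)}\le C_\delta\big(h^2+h^{1+c_*}+e^{-\mathcal L(T+1)}\big).$$
The first two terms are absorbed. ∎

**Proof of Theorem C.** If $p$ were singular, the hypothesis would give $\mathcal L_p(t)/t\to\infty$. This contradicts Proposition 6.3. ∎

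## 7. Blow-up and dimension

Again primes denote derivatives in $\log r$. Suppose $\Sigma_j$ converges smoothly to a plane and $V_j$ has height $O(h_j)$ over $\Sigma_j$, locally uniformly, with $h_j\to0$. Divide $\mathsf p_\#(|y|^2dV)$, $\mu$ and $\nu$ by $h_j^2$. A subsequence converges weakly to $U\,dx$, $\mu$ and $\nu$. By (2.1), (2.4), (2.5) and Theorem 2.2,
$$\Delta U=2\operatorname{tr}\mu,\qquad\nabla\nu=\operatorname{div}\mu,\qquad-C\operatorname{tr}\mu\le2\nu\le\operatorname{tr}\mu,\qquad\begin{pmatrix}U&\frac12\nabla U^T\\\frac12\nabla U&\mu\end{pmatrix}\ge0.\tag{7.1}$$
Here $\frac12\nabla U$ is the limit of $h_j^{-2}\mathsf p_\#(\mathsf b^Ty\,dV)$.

Call any solution $(U,\mu,\nu)$ of (7.1) a *triple*. For fixed $C$, triples are closed under rescaling and weak limits. At any centre, the quantities of Section 5 satisfy
$$H'=J=2T,\qquad D'=2(D-T)+2R,\qquad T^2\le HR,\qquad D\le T.\tag{7.2}$$

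**Lemma 7.1.** Let $V_j$ be dilations of $V$ about points $p_j$ of density $Q$, by factors tending to infinity. Suppose $V_j\to Q|\pi|$ for a plane $\pi$. Let $\Sigma_j\ni p_j$ be minimal, converge smoothly to $\pi$, and satisfy $\mathsf h_{\Sigma_j}(p_j,8)\le Ch_j$, with $h_j\to0$. Then
$$\mathsf h_{\Sigma_j}(p_j,r)\le C'h_jr^{19/20}\qquad(r\le8),\tag{7.3}$$
with $C'$ independent of $j$. Moreover every limit triple has $D\ge H$ at the origin for $r\le4$.

*Proof.* By monotonicity, the mass ratios at $p_j$ tend to $Q$, uniformly over bounded radii.

First assume (7.3). Write $h=h_j$ and $\ell=h^3$. At radii $r\ge\ell$ the relative height is at most $Ch^{17/20}$, so (5.2) and (5.3) apply with $\beta=1$. For $W=r^{-2}(D-H)$, the terms in $Z$ cancel and $R-J+H\ge0$. Hence
$$W'\ge-C\kappa_jh^2r^{9/10}-Ch^3r^{-3/20},$$
where $\kappa_j\to0$ bounds the geometry.

At radius $\ell$, ambient monotonicity gives
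$$\ell^{-m}\int\varphi\big(\operatorname{dist}(p_j,\cdot)/\ell\big)\,d\|V_j\|\ge Q\int_{\mathbb R^m}\varphi(|x|)\,dx-C\ell.$$
The integrand equals $\varphi_\ell-\frac12\chi_\ell|y|^2/\ell^2+O(\ell+|y|^4/\ell^4)$. Therefore $W\ge-Ch^3$ at $r=\ell$. Integrating gives $W\ge-o(h^2)$ at every fixed radius. Thus $D\ge H$ in the limit.

Now suppose (7.3) fails. The supremum of $r^{-19/20}\mathsf h_{\Sigma_j}(p_j,r)$ is finite, because $p_j\in\Sigma_j$. Along a subsequence it is attained within a factor two at radii $r_j\to0$. Dilate $r_j$ to one, and let $h_j'\le1$ be the new height in the unit ball. The height in $\mathbf B_r$ is then at most $2h_j'r^{19/20}$.

The dilated varifolds subconverge to a cone, because their mass ratios tend to $Q$. This cone has sublinear height, so it is the reference plane. Hence $h_j'\to0$.

Normalizing by $h_j'$ gives an entire triple with $U\le C|x|^{19/10}$. By (2.3), $U\not\equiv0$. The first part of the proof gives $D\ge H$ at all radii. Then $H'\ge2H$ by (7.2), so $H\ge cr^2$ for large $r$. This contradicts the growth bound. ∎

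**Lemma 7.2.** Consider a triple on $B_{10}$ with $U\not\equiv0$ in $B_2$. Let $E\subset\bar B_1$ be a compact set of centres at which $D\ge H$ for all $r\le4$. Then
$$\gamma(x)=\lim_{r\to0}\frac{\log H_x}{2\log r}$$
exists and is finite on $E$, and $\dim_{\mathcal H}E\le m-1$. If $\gamma>1$ on $E$, then $\dim_{\mathcal H}E\le m-2$.

*Proof.* Fix $x\in E$. At $r=4$ we have $H>0$. While $H>0$, put $N=D/H$ and $\tilde N=T/H$, so that $\tilde N\ge N\ge1$. By (7.2),
$$(\log H)'=2\tilde N,\qquad N'=2(\tilde N-1)(\tilde N-N)+2(R/H-\tilde N^2)\ge2(\tilde N-N)^2.\tag{7.4}$$
Thus $N$ is monotone and bounded, and $\tilde N-N$ is square integrable in $\log r$. It follows that $H$ is positive and doubling at all smaller radii, and that $\gamma(x)=\lim_{r\to0}N$.

Suppose $\mathcal H^s(E)>0$ with $s>m-2$. Pass to a compact subset of finite positive $\mathcal H^s$-measure on which $\gamma$ is continuous. Blow up at a point of positive upper $\mathcal H^s_\infty$-density, normalizing by $H$. Let $\gamma$ now denote the value at that point.

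We obtain an entire triple with $N\equiv\gamma$ and $H=r^{2\gamma}$ at the origin. We also obtain a compact set $E'\ni0$ with $\mathcal H^s_\infty(E')>0$, at whose points $D\ge\gamma H$ for all radii.

For $x\in E'$, the growth of $H$ at infinity and (7.4) force $N\equiv\gamma$. Hence $D=T=\gamma H$ and $R=\gamma^2H$. In particular $2\nu=\operatorname{tr}\mu$.

With $w=\cdot-x$, the nonnegative quadratic form in (7.1) therefore vanishes on $(\gamma,-w)$. So $\mu w=\frac\gamma2\nabla U$. Subtracting the same identity for the origin gives $\mu x=0$ for all $x\in E'$.

Since $\mu\ne0$, the set $E'$ does not span $\mathbb R^m$, and so $s\le m-1$. Since $s>m-2$, it spans a hyperplane, say $\{x_1=0\}$. Then $\mu=2\nu\,e_1\otimes e_1$, and $\nabla\nu=\operatorname{div}\mu$ forces $\nu$ to be constant. Thus $T=cr^2$ and $\gamma=1$. This proves both assertions. ∎

**Proof of Theorems A and B.** By Almgren's stratification theorem, the points with no planar tangent cone have dimension at most $m-1$. All other points, including those of $\mathcal B$, have integer density. Every $p\in\mathcal B$ satisfies $\mathcal L_p(t)\ge\alpha t$ for some $\alpha\in(0,1)$ and all large $t$. By countable decomposition, it suffices to prove $\mathcal H^s(E)=0$ in two cases:

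- **(A)** $s>m-1$, and $E$ is the set of singular points of a fixed integer density $Q$.
- **(B)** $s>m-2$, and $E$ is the set of points of $\mathcal B$ of density $Q$ with $\mathcal L_p(t)\ge\alpha t$ for all $t\ge t_*$, where $\alpha$ and $t_*$ are fixed.

*The blow-up.* Suppose $\mathcal H^s(E)>0$. Choose $p\in E$ and $r_j\to0$ with $\mathcal H^s_\infty(E\cap\mathbf B_{r_j}(p))\ge cr_j^s$. Dilate $r_j$ to one. Along a subsequence, the closures of the dilated sets converge to a compact set $E_\infty\subset\bar{\mathbf B}_1$ with $\mathcal H^s(E_\infty)>0$, and $V_j$ converges to a tangent cone.

In case (A), upper semicontinuity of density puts $E_\infty$ in the spine of this cone. The cone is therefore $Q|\pi|$ for a plane $\pi$. In case (B) the same conclusion follows from $p\in\mathcal B$.

In the dilated units, $h_j:=\mathsf h(p,40)\to0$. Apply Lemma 5.2 on $\mathbf B_{40}$ with $\varsigma=1/2$. It gives minimal submanifolds $\Sigma_j\subset\mathbf B_{20}$ over which the height is at most $Ch_j$. They converge smoothly to $\pi$ in the interior. Proposition 6.3 and (5.1) give
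$$\mathsf h_{\Sigma_j}(p,1)\ge c\,\mathsf h(p,1)\ge c_ph_j.\tag{7.5}$$
By (2.3), a limit triple $(U,\mu,\nu)$ has $U\not\equiv0$ in $B_2$. Add to $\nu$ the largest constant multiple of Lebesgue measure for which $2\nu\le\operatorname{tr}\mu$ still holds in $B_{10}$. The result is again a triple.

*The inequality $D\ge H$ on $E_\infty$.* Let $x\in E_\infty$, and choose points $p_j\to x$ in the dilated sets. Solve the Dirichlet problem over $\Sigma_j\cap\mathbf B_{15}$ with boundary values constant in the normal frame. By the inverse function theorem, we obtain a minimal graph $\Sigma_j'$ through $p_j$ whose $C^{10}$ norm is at most $C\operatorname{dist}(p_j,\Sigma_j)$.

Lemma 7.1 applied to $\Sigma_j'$ gives $\mathsf h(p_j,r)\le C'h_jr^{19/20}$. Using (5.4) with $r=Ch_j^{c_*}$, we find $\operatorname{dist}(p_j,\Sigma_j)=o(h_j)$.

Heights and tilts relative to $\Sigma_j$ and $\Sigma_j'$ thus differ by $o(h_j)$. A limit triple relative to $\Sigma_j'$ therefore has the form $(U,\mu,\nu')$. By (7.1), $\nu'-\nu$ is constant, and our choice of $\nu$ gives $\nu'\le\nu$. Lemma 7.1 now yields $D\ge H$ at $x$ for $r\le4$.

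Lemma 7.2 gives $\dim_{\mathcal H}E_\infty\le m-1$. This is a contradiction in case (A), and Theorem A follows.

*Case (B).* By (5.1) and (7.5), $\mathsf h(p_j,2)$ is comparable to $h_j$. Apply Corollary 6.2 at $p_j$ and at this radius. It gives radii $\rho_j\to0$ with $\rho_j\ge h_j^{2\delta_0^2}$ and
$$\mathsf h(p_j,\rho_j)\le C\rho_jh_j^{1+c_0}\le Ch_j\rho_j^{1+\alpha/4}.$$
By (5.4), the same bound holds for $\mathsf h_{\Sigma_j}(p_j,\rho_j/2)$. Lemma 5.1, centred at $p_j$ with $\beta=1+\alpha/4$, then gives
$$\mathsf h_{\Sigma_j}(p_j,r)\le Ch_jr^{1+\alpha/4}\qquad(\rho_j\le r\le1).$$
Hence $\gamma\ge1+\alpha/4$ on $E_\infty$. Lemma 7.2 gives $\dim_{\mathcal H}E_\infty\le m-2$, a contradiction. This proves Theorem B. ∎
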